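\documentclass[a4paper,reqno]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The skin effect in two dimensions]{The non-Hermitian skin effect and the generalised Brillouin zone in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

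\begin{abstract}
We determine the exponential profile of the eigenmodes of a non-Hermitian single-band lattice of finite range, truncated to a large planar domain with smooth, curved boundary. At every energy satisfying an explicit and generic non-degeneracy condition, we prove that each eigenmode decays throughout the domain at exactly the rate which minimises the Ronkin function of the symbol. The rate is therefore independent of the shape, as predicted by the amoeba formulation of non-Bloch band theory. We also prove that, on the Bloch spectrum with finitely many curves removed, eigenmodes condense exponentially at the boundary if and only if a vector of mean winding numbers is non-zero. No disorder, symmetry or separability is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a lattice with non-reciprocal couplings, the eigenmodes of a finite sample may accumulate at its boundary. This non-Hermitian skin effect is well understood for chains. A winding number decides at which end a mode condenses, and the generalised Brillouin zone gives its decay rate \cite{SS,YW,YM}. Ammari, Barandun, Cao, Davies and Hiltunen \cite{ABCDH} established this picture for subwavelength resonators with an imaginary gauge potential, by reducing the problem to a tridiagonal, almost Toeplitz matrix. Later work treats long-range couplings \cite{3D}, block Toeplitz matrices \cite{KSB} and general banded matrices \cite{dBH1,dBH2}. These theories rest on the lattice having one direction of periodicity.

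For planar lattices the corresponding question has remained open. Zhang, Yang and Fang \cite{ZYF} argued that a skin effect occurs whenever the Bloch spectrum has positive area. Wang, Song and Wang \cite{WSW} proposed the \emph{amoeba formulation}, according to which the decay rate at energy $E$, in a generic shape such as a disc, is the minimum point $\mu(E)$ of a convex function called the Ronkin function. Their argument uses Szeg\H o's limit theorem, which does not apply inside the spectrum, and numerical evidence. Other authors have reported shape-dependent spectra and scale-free or algebraic localisation, mainly in polygons, and have proposed different Brillouin zones \cite{XXH,ZSS}. The obstacle to a proof is that the number of boundary conditions grows with the sample, so that there is no transfer matrix of fixed size.

Here, we prove the prediction of \cite{WSW} for the eigenmodes. Let a single-band lattice operator of finite range be truncated to $L\Omega\cap\Z^2$, where $\Omega$ is, for instance, a disc or any bounded domain with analytic boundary. Let $\psi^L$ be normalised eigenvectors whose eigenvalues tend to a \emph{regular} energy $E$ (Definition~\ref{def:regular}). Theorem~\ref{thm:gbz} states that, for every non-empty open set $O\subset\Omega$,
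\begin{equation}\label{eq:main}
\lim_{L\to\infty}\frac1L\log\|\psi^L\|_{\ell^2(LO\cap\Z^2)}
=\sup_{x\in O}\mu(E)\cdot x-\sup_{x\in\Omega}\mu(E)\cdot x .
\end{equation}
This holds for every such sequence of eigenvectors of the clean system. Regularity is a condition on the symbol alone. For almost every symbol with nearest-neighbour terms, it holds on the whole spectrum proposed in \cite{WSW}, apart from an algebraic curve. For the chain in \cite{ABCDH}, the minimum point of the Ronkin function is $-\gamma\ell/2$, so \eqref{eq:main} is the planar, two-sided counterpart of \cite[Theorem 3.1]{ABCDH}.

We also identify the topological origin of the effect. For every symbol, and all energies of the Bloch spectrum outside finitely many curves, exponential condensation occurs exactly when the vector $\mathbf w(E)$ of mean winding numbers is non-zero. The modes then condense on the part of the boundary where the inward normal $\nu$ satisfies $\mathbf w(E)\cdot\nu\ge0$. This gives a rigorous form to the classification by net winding numbers suggested in \cite{XXH}. In particular, positive spectral area alone does not produce exponential localisation in our domains.

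The proof counts conditions at a boundary point where the mode is largest. Extended by zero, the mode solves the lattice equation up to a source supported in a thin strip. Every complex Bloch wave which is absent from the interior forces a zero on the Fourier--Laplace transform of that source, while the width of the strip limits the density of zeros. In the gauge $\mu(E)$ these two densities agree. If the mode were exponentially small somewhere, further waves would be absent, and the count would fail. The count is a version of Coburn's lemma \cite{Coburn}, and it uses the relation between mean values and densities of zeros due to Jessen and Tornehave \cite{JT}. We also borrow local limits from the theory of limit operators \cite{RRS} and Gaussian transforms from analytic microlocal analysis \cite{Sj}. Boundary points with rational normal need a separate argument, based on analytic continuation along the complex band structure.

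Section~\ref{sec:prelim} sets up the problem and proves the interior estimates. Section~\ref{sec:skin} contains the boundary count and the condensation theorem. In Section~\ref{sec:gbz} we prove \eqref{eq:main} and examine the set of regular energies. Section~\ref{sec:end} records what remains open, and Appendix~\ref{app} collects four estimates on holomorphic functions.

\section{Preliminaries}\label{sec:prelim}

Let $S\subset\Z^2$ be a finite set which contains $0$ and whose convex hull has $0$ in its interior. We consider a symbol
\[
a(\zeta)=\sum_{m\in S}a_me^{m\cdot\zeta},\qquad \zeta\in\C^2,
\]
with $a_m\in\C$ and $a_m\neq0$ for $m\ne0$. The dot product is bilinear. Symbols are regarded as Laurent polynomials in $(e^{\zeta_1},e^{\zeta_2})$. A symbol $P$ with coefficients $p_m$ acts on sequences by $(Pu)_n=\sum_mp_mu_{n+m}$. With $\hat u(\zeta)=\sum_nu_ne^{-\zeta\cdot n}$, we have $\widehat{Pu}=P\hat u$.

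A unit vector is \emph{rational} if it is parallel to an integer vector. Throughout, $\Omega\subset\R^2$ is a bounded connected open set with $C^2$ boundary and inward unit normal $\nu(x)$, and we assume that
\begin{equation}\label{eq:domain}
\nu(x)\text{ is rational for only countably many }x\in\partial\Omega .
\end{equation}
This holds if $\Omega$ is strictly convex or if $\partial\Omega$ is real-analytic. The finite system is the Toeplitz matrix
\[
T_L=(a_{n'-n})_{n,n'\in\Lambda_L},\qquad\Lambda_L=L\Omega\cap\Z^2 .
\]
Vectors on $\Lambda_L$ are extended by zero. We write $\|\cdot\|$ for the $\ell^2$ norm, $\|\cdot\|_X$ for the norm over $X\cap\Z^2$, and $\T^2=\R^2/2\pi\Z^2$.

\begin{definition}[Ronkin function and Fermi points]
The \emph{Ronkin function} of a symbol $P$ is
\[
R_P(\mu)=\frac1{4\pi^2}\int_{\T^2}\log|P(\mu+i\theta)|\dd\theta,\qquad\mu\in\R^2,
\]
and we abbreviate $R_{a-E}$ to $R_E$. The \emph{Fermi points} of $(E,\mu)$ are the $k\in\T^2$ with $a(\mu+ik)=E$. A Fermi point, or a zero of a symbol, is \emph{transversal} if the two partial derivatives of the symbol there are linearly independent over $\R$.
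\end{definition}

We use the following standard facts \cite{PR,WSW}. The function $R_E$ is finite and convex, and $R_E(\mu)=h(\mu)+O(1)$ with $h(\mu)=\max_{m\in S}m\cdot\mu$. In particular, it attains its minimum. If $(E,\mu)$ has finitely many Fermi points, then $\partial_jR_E(\mu)$ is the winding number of $\theta_j\mapsto a(\mu+i\theta)-E$, averaged over the other angle. If there are none, then $\nabla R_E(\mu)\in\Z^2$. We denote one-sided directional derivatives by $\partial_\nu^+$.

\begin{definition}[Regular energy]\label{def:regular}
An energy $E\in\C$ is \emph{regular} if $a-E$ has no repeated factor and $R_E$ has a minimum point $\mu(E)$ at which the Fermi points are finite in number and include a transversal one.
\end{definition}

A repeated factor makes $E$ a critical value of $a$ on $\C^2$, so the first condition excludes only finitely many energies.

\subsection{Complex Bloch waves at a boundary}
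In the rest of this section and in Sections~\ref{sec:strip} and~\ref{sec:peaks}, we fix $\mu_0\in\R^2$ and $E\in\C$, and assume that $P=a(\mu_0+\cdot)-E$ has no repeated factor.

For a unit vector $\nu$, let $\tau$ be its rotation by $\pi/2$. For $\mu\in\R^2$, set
\[
\gamma(\mu,\nu)=\{\zeta\in\C^2/2\pi i\Z^2:\ P(\zeta)=0,\ \partial_\nu P(\zeta)\ne0,\ \Re\zeta\in\mu+\R\nu\}.
\]
This is a one-dimensional manifold. It is locally parametrised by the tangential wave number $\eta\in\R$, as
\begin{equation}\label{eq:sheet}
\zeta(\eta)=\mu+i\eta\tau+t(\eta)\nu .
\end{equation}
By the \emph{length} of a subset we always mean its measure with respect to $\dd\eta$.

\begin{definition}[Sheet]
A \emph{sheet} of $\gamma(\mu,\nu)$ is a function $t$, holomorphic near a disc $|\eta-\eta_0|\le4r$ with $\eta_0\in\R$, such that $P=0\ne\partial_\nu P$ along \eqref{eq:sheet}. Its \emph{arc} is $\zeta((\eta_0-r,\eta_0+r))$, and we write $I=[\eta_0-2r,\eta_0+2r]$. It is an \emph{$M$-sheet}, where $M\ge1$, if $|\Re t|<Mr$ and $|t'|<M$ on the disc.
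\end{definition}

By the implicit function theorem, an $M$-sheet persists under small changes of $P$, $\mu$ and $\nu$. A transversal zero $ik$ of $P$, with $k$ real, lies on $\gamma(0,\nu)$ for every $\nu$. At such a point $t'=-i\partial_\tau P/\partial_\nu P$ has non-zero real part, so $\Re t$ changes sign.

\begin{lemma}\label{lem:count}
The second derivative of $s\mapsto2\pi R_P(s\nu)$ is the image under $\Re t$ of the length measure on $\gamma(0,\nu)$. In particular, the part of $\gamma(0,\nu)$ where $\Re t>0$ has length
$2\pi\big(h(\nu)-\partial_\nu^+R_P(0)\big)$.
\end{lemma}

\begin{proof}
As $P$ has no repeated factor, the set $\{P=\partial_\nu P=0\}\subset\C^2$ is a countable union of points and of complex lines parallel to $\nu$. Hence the zeros of $t\mapsto P(i\eta\tau+t\nu)$ are simple for all but countably many $\eta$. Take $\chi\in C_c^\infty(\R)$, and $\beta\in C_c^\infty(\R^2)$ whose translates by $2\pi\Z^2$ sum to one. Write $s\nu+i\theta=i\eta\tau+t\nu$. Since the translates of $\partial_\nu^2\beta$ sum to zero,
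\[
4\pi^2\!\int\chi''(s)R_P(s\nu)\dd s
=\iint\Delta_t\big(\chi(s)\beta(\theta)\big)\log|P|\dd s\dd\theta
=2\pi\!\int_{\gamma(0,\nu)}\chi(\Re t)\dd\eta .
\]
The last claim follows because the slope of $R_P(s\nu)$ tends to $h(\nu)$ as $s\to\infty$.
\end{proof}

Consequently, $R_E$ is differentiable wherever there are finitely many Fermi points. Moreover, $R_E$ is not affine on any segment issuing from a point $\mu$ with a transversal Fermi point. At a regular energy, the minimum point $\mu(E)$ is therefore unique and $\nabla R_E(\mu(E))=0$.

\subsection{Quasimodes}
The parameter $L$ runs through a sequence tending to infinity. A quantity is \emph{negligible} if it is $O(e^{-cL})$ for some $c>0$, uniformly in the variables indicated. Let $E_L\to E$ and $P_L=a(\mu_0+\cdot)-E_L$.

\begin{definition}[Quasimode and peak]
A \emph{quasimode} is a sequence of unit vectors $u=u^L$ on $\Lambda_L$ such that
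\[
P_Lu=f+v,
\]
where $f$ vanishes on $\Lambda_L$, while $v$ is supported in $\Lambda_L$ and negligible. A point $x_0\in\partial\Omega$ is a \emph{peak} if, along a subsequence, there are sites $n$ with $n/L\to x_0$ and $|f_n|\ge e^{-o(L)}$.
\end{definition}

If $T_L\psi=E_L\psi$, then $e^{-\mu_0\cdot n}\psi_n$, once normalised, is a quasimode with $v=0$. The source $f$ is bounded and is supported within a bounded distance of $L\partial\Omega$. By compactness, $f_n$ is negligible for $n/L$ outside any neighbourhood of the set of peaks. The next lemma shows that every quasimode has a peak.

\begin{lemma}\label{lem:division}
There are $C$ and $N$ such that $\|u\|\le CL^{2N}\|P_Lu\|$ for all vectors $u$ on $\Lambda_L$.
\end{lemma}

\begin{proof}
Choose a basis of $\Z^2$ in which a single point of $S$ has the largest first coordinate. Up to a monomial, $P_L$ is then a polynomial in $e^{\zeta_1}$ of some degree $N$, with a fixed non-zero leading coefficient. Thus $\{\theta\in\T^2:|P_L(i\theta)|\le s\}$ has measure $O(s^{1/N})$. Since $|\hat u(i\theta)|\le CL\|u\|$, this set carries at most half of $\int|\hat u|^2$ when $s=cL^{-2N}$. Parseval's identity gives the result.
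\end{proof}

We describe a quasimode away from its source through the Gaussian transform
\[
U(x,\zeta)=\sum_nu_n\,e^{-\zeta\cdot n-(n-Lx)\cdot(n-Lx)/2L}.
\]
The following lemma is a lattice version of the elliptic regularity and propagation theorems for analytic singularities \cite{Sj}.

\begin{lemma}\label{lem:interior}
Let $u$ be a quasimode, and let $O\subset\R^2$ be a connected open set such that $P_Lu$ is negligible on $LK$ for every compact $K\subset O$. Let $k\in\R^2$, and assume that either
\begin{enumerate}[(i)]
\item $P(ik)\ne0$; or
\item $ik$ is a transversal zero of $P$, and $u$ is negligible on $LB$ for some disc $B\subset O$.
\end{enumerate}
Then, for every compact $K\subset O$, $U(x,\zeta)$ is negligible for $x\in K$ and $\zeta$ in a neighbourhood of $ik$.
\end{lemma}

\begin{proof}
The function $U(\cdot,ik)$ is entire and locally of size $e^{O(L)}$, and
\[
U(x,ik+\xi)=e^{L(\xi\cdot\xi/2-\xi\cdot x)}U(x-\xi,ik).
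\]
By Lemma~\ref{lem:tc}, applied to each variable in turn, it suffices to treat $\zeta=ik$ and real $x$. We have
\begin{equation}\label{eq:U}
U(x,ik)=\frac L{2\pi}\int_{\R^2}e^{L(-|\theta-k|^2/2+ix\cdot(\theta-k))}\,\hat u(i\theta)\dd\theta .
\end{equation}
Let $\beta\in C_c^\infty(\R^2)$ have small support and equal one near $0$.

In case (i), inserting $\beta(\theta-k)$ in \eqref{eq:U} causes a negligible error. Substitute $\hat u=P_L^{-1}\sum_n(P_Lu)_ne^{-in\cdot\theta}$. The terms with $n/L$ close to $x$ are negligible by assumption, and the others by Lemma~\ref{lem:phase}.

In case (ii), the equation $P_L(i\theta)=\kappa_1+i\kappa_2$ defines real-analytic coordinates $\theta=\Theta_L(\kappa)$ near $k$. They converge, on a complex neighbourhood of $0$, to a map $\Theta$ with $\Theta(0)=k$. Let $J=D\Theta(0)^{\top}$, and choose $b>0$ with $|\Theta(\kappa)-k|^2\ge4b|\kappa|^2$ on $\supp\beta$. Set
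\[
W(X)=\int\beta(\kappa)\,e^{L(-b|\kappa|^2+iX\cdot\kappa)}\,\hat u(i\Theta_L(\kappa))\dd\kappa
=\sum_nu_n\,\mathcal K(X,n/L),\qquad X\in\R^2 .
\]
The kernel $\mathcal K(X,x)$ is bounded and, by Lemma~\ref{lem:phase}, negligible away from $X=Jx$. Hence $W$ is negligible on compact subsets of $JB$. The choice of coordinates gives
\[
(\partial_{X_1}+i\partial_{X_2})W(X)=iL\sum_n(P_Lu)_n\,\mathcal K(X,n/L),
\]
which is negligible on compact subsets of $JO$. Let $D$ be a connected open set, relatively compact in $JO$, which meets $JB$. Subtracting from $W$ the Cauchy transform of $\mathbf 1_D\bar\partial W$ leaves a function which is holomorphic on $D$, polynomially bounded in $L$, and negligible on a disc. By Lemma~\ref{lem:tc}, $W$ is negligible on all compact subsets of $JO$.

Finally, put
\[
\Psi_x(X)=\frac{L^2}{4\pi^2}\int\beta\,|\det D\Theta_L|\,
e^{L(b|\kappa|^2-|\Theta_L-k|^2/2+ix\cdot(\Theta_L-k)-iX\cdot\kappa)}\dd\kappa .
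\]
Insert $\beta(\kappa)^2$ in \eqref{eq:U}. By Fourier inversion, $U(x,ik)$ differs negligibly from $\frac L{2\pi}\int\Psi_xW\dd X$. Near $X=Jx$, the factor $W$ is negligible and $|\Psi_x|\le e^{o(L)}$. Elsewhere $W=O(L)$, and $(1+|X|)^3\Psi_x$ is negligible by Lemma~\ref{lem:phase}.
\end{proof}

\section{Skin effect}\label{sec:skin}

We first bound the set of Bloch waves to which a source in a straight strip can be orthogonal. We then transfer this bound to the curved boundary and deduce the condensation of the eigenmodes.

\subsection{Sources in a strip}\label{sec:strip}
Let $\mathsf f$ be a bounded sequence on $\Z^2$, supported in a strip $\{\rho_0-h(\nu)\le\nu\cdot n\le\rho_0\}$. We say that the arc of a sheet of $\gamma(\mu,\nu)$ \emph{annihilates} $\mathsf f$ if
\begin{equation}\label{eq:annihilate}
\sum_n\mathsf f_n\int\chi(\eta)\,e^{-i\eta\,\tau\cdot n-t(\eta)\,\nu\cdot n}\dd\eta=0
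\qquad\text{for all }\chi\in C_c^\infty((\eta_0-r,\eta_0+r)).
\end{equation}
The sum converges absolutely, since the strip has $O(1)$ sites per unit length.

\begin{lemma}\label{lem:strip}
Let $\mathcal D\subset\gamma(\mu,\nu)$ have length $|\mathcal D|>2\pi h(\nu)$ and be covered by arcs which annihilate $\mathsf f$. Assume that either
\begin{enumerate}[(i)]
\item $\nu$ is irrational and $\mathcal D$ is a finite union of disjoint compact arcs; or
\item $\nu$ is rational and $\mathcal D$ is a finite union of compact components of $\gamma(\mu,\nu)$.
\end{enumerate}
Then $\mathsf f=0$.
\end{lemma}

\begin{proof}
For $\eta\in\R$, let $Z_\eta=\{t\in\C:\mu+i\eta\tau+t\nu\in\mathcal D\}$. We claim that, for every $\eta$,
\begin{equation}\label{eq:density}
\#\{t\in Z_\eta:|t|\le T\}=\frac{|\mathcal D|}{2\pi^2}\,T+o(T).
\end{equation}
In case (i), an arc of length $l$ contributes one point for each $m\in\Z^2$ with $2\pi\tau\cdot m$ in a certain interval of length $l$, and this point is $2\pi i\,\nu\cdot m+O(1)$. So \eqref{eq:density} follows from Weyl's equidistribution theorem. In case (ii), let $\ell\nu$ be a primitive integer vector, with $\ell>0$. Then $\mathcal D$ is a covering of the circle $\eta\in\R/(2\pi/\ell)\Z$, of degree $\ell|\mathcal D|/2\pi$, and $Z_\eta$ has period $2\pi i\ell$. This again gives \eqref{eq:density}.

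Suppose that $\mathsf f\ne0$. Take $\chi_0\in C_c^\infty((-1,1))$, non-negative and with integral one, and let $\phi(y)=\int\chi_0(\xi)e^{-i\xi y}\dd\xi$. Then $|\phi|\ge1/2$ on $[-1,1]$. For $N\ge1$, set
\[
\mathsf M_N=\sup_{\theta\in\R^2,\ b\in\R}\Big|\sum_n\mathsf f_n\,\phi\Big(\frac{\tau\cdot n-b}N\Big)e^{-i\theta\cdot n}\Big|\in(0,\infty).
\]
Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:window}
\sum_{|\tau\cdot n-b|\le N}|\mathsf f_n|\le CN^{1/2}\,\mathsf M_N\qquad\text{for all }b .
\end{equation}
Choose $b_N$ and $\theta_N\in[0,2\pi]^2$ which realise at least half of the supremum. Let $\eta_N=\tau\cdot\theta_N$ and
\[
\Phi_N(t)=\frac1{\mathsf M_N}\sum_n\mathsf f_n\,\phi\Big(\frac{\tau\cdot n-b_N}N\Big)e^{-i\eta_N\tau\cdot n-t\,\nu\cdot n}.
\]
This entire function of exponential type is bounded by one on $i\R$. By the Phragm\'en--Lindel\"of principle,
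\begin{equation}\label{eq:type}
\log|\Phi_N(t)|\le-\rho_0\Re t+h(\nu)\max(\Re t,0).
\end{equation}
Also $|\Phi_N(i\nu\cdot\theta_N)|\ge1/2$. Along a subsequence, $\eta_N\to\eta_*$ and $\Phi_N\to\Phi\not\equiv0$ locally uniformly.

Each point of $Z_{\eta_*}$ is $t(\eta_*)$ for a sheet satisfying \eqref{eq:annihilate}, with $|\eta_*-\eta_0|<r$. For large $N$ we may take $\chi(\eta)=N\chi_0(N(\eta-\eta_N))e^{i(\eta-\eta_N)b_N}$. With $y=\tau\cdot n-b_N$, two integrations by parts show that the integral in \eqref{eq:annihilate} is
\[
\phi(y/N)\,e^{-i\eta_N\tau\cdot n-t(\eta_N)\nu\cdot n}+O\big(N^{-1}(1+|y|/N)^{-2}\big).
\]
By \eqref{eq:window}, it follows that $\Phi_N(t(\eta_N))=O(N^{-1/2})$. Thus $\Phi$ vanishes on $Z_{\eta_*}$. The right-hand side of \eqref{eq:type} has mean $h(\nu)T/\pi$ on the circle $|t|=T$. Jensen's formula and \eqref{eq:density} now give $|\mathcal D|\le2\pi h(\nu)$, a contradiction.
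\end{proof}

\subsection{Position of the peaks}\label{sec:peaks}
Both of our theorems are consequences of the next result.

\begin{proposition}\label{prop:peak}
Let $x_0$ be a peak of a quasimode $u$, and let $\nu_0=\nu(x_0)$. Then
\[
\partial^+_{\nu_0}R_P(0)\ge0 .
\]
The inequality is strict if $P$ has a transversal zero $ik$ with $k\in\R^2$, and $u$ is negligible on $LB$ for some disc $B\subset\Omega$.
\end{proposition}

\begin{proof}
We pass to the subsequence in the definition of a peak. Fix $A_0\ge1$ such that $|\nu_0\cdot(x-x_0)|\le A_0\delta^2/2$ on $\partial\Omega\cap B(x_0,3\delta)$ for all small $\delta$, and let
\[
\mathcal C_\delta=\{x\in B(x_0,3\delta):|\nu_0\cdot(x-x_0)|\le2A_0\delta^2\}.
\]
Given a site $n_L\in\supp f$, let $\nu_L$ be the normal at the boundary point nearest to $n_L/L$, and write $n-n_L=y\tau_L+\rho\nu_L$. Since $\partial\Omega$ is $C^2$, there are $A\ge1$ and $0<\delta_0\le1/(32A)$ such that, for large $L$,
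\begin{equation}\label{eq:parabola}
|\rho|\le A(1+y^2/L)
\end{equation}
for all $n\in\supp f$ with $|n-n_L|\le4\delta_0L$. We may also arrange the following. If $\delta\le\delta_0$ and $|n_L/L-x_0|\le\delta^2$, then every $n\in L(\mathcal C_\delta\setminus B(x_0,\delta))$ satisfies \eqref{eq:parabola}, because there $\delta L/2\le|y|\le4\delta L$ and $\rho=O(\delta^2L)$.

\medskip\noindent\emph{Step 1: absent waves.}
Call an $M$-sheet of $\gamma(0,\nu_0)$ \emph{absent} if, for some $\delta\le\delta_0/M$, there are uniformly bounded sequences $g=g^L$ such that
\begin{enumerate}[(a)]
\item $g$ is supported in $L\mathcal C_\delta$ and equals $f$ on $LB(x_0,\delta)$;
\item $e^{L\zeta\cdot x_0}\hat g(\zeta)$ is negligible on the zeros of $P_L$ in a fixed neighbourhood of $\zeta(I)$.
\end{enumerate}
We construct $g$ from the identity
\begin{equation}\label{eq:commutator}
P_L(\omega u)=\omega f+\omega v+[P_L,\omega]u,
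\end{equation}
where $\omega$ is a cut-off. The transform of the left-hand side vanishes on the zeros of $P_L$.

First, every sheet with $\Re t>0$ on $I$ is absent. Indeed, let $\omega$ be the indicator function of $LQ$, where
\[
Q=\{x\in B(x_0,2\delta):\nu_0\cdot(x-x_0)\le A_0\delta^2\}.
\]
Let $g$ be $\omega f$ plus the part of the commutator located outside $LB(x_0,\delta)$. Then (a) holds. The rest of the commutator is supported where $\nu_0\cdot(n-Lx_0)=A_0\delta^2L+O(1)$, and there $e^{-\zeta\cdot(n-Lx_0)}$ is negligible for $\zeta$ near $\zeta(I)$. The contribution of $\omega v$ is negligible if $\delta$ is small. This proves (b).

Secondly, under the additional hypotheses of the proposition, all sufficiently small sheets centred at $ik$ are absent. As $\Re t$ vanishes at the centre, they are $M$-sheets for one value of $M$. Fix a small $\delta\le\delta_0/M$, let $D=B(x_0,2\delta)$, and take
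\[
\omega_n=\int_D\mathcal G(n,x)\dd x,\qquad\mathcal G(n,x)=\frac L{2\pi}e^{-|n-Lx|^2/2L}.
\]
Then
\[
([P_L,\omega]u)_n=\sum_{m\ne0}p_mu_{n+m}\int(\mathbf 1_D-\mathbf 1_{D+m/L})(x)\,\mathcal G(n+m,x)\dd x .
\]
Split the integral according to whether $\operatorname{dist}(x,\partial\Omega)\ge\delta^2/2$ or not. The transform of the first part is a combination of integrals of $LU(x,\zeta)$ over a compact set disjoint from $\partial\Omega$. It is negligible for $\zeta$ near $ik$, by Lemma~\ref{lem:interior}(ii) for $x\in\Omega$ and by Gaussian decay for $x\notin\overline\Omega$. The second part is bounded, and is negligible outside $L(\mathcal C_\delta\setminus B(x_0,\delta))$. Its sum with $\omega f$ therefore differs negligibly from a bounded sequence $g$ satisfying (a). All the sequences are supported in $|n|=O(L)$, so negligible sequences have negligible transforms when $\Re\zeta$ is small. Hence (b) holds in a neighbourhood of $ik$.

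Now suppose that one of the two assertions of the proposition fails. By Lemma~\ref{lem:count}, the arcs of absent sheets then cover a set of length greater than $2\pi h(\nu_0)$. For the second assertion, this uses the fact that $\Re t<0$ on one side of $ik$. We fix finitely many disjoint compact arcs, of total length greater than $2\pi h(\nu_0)$, each inside the arc of an absent sheet. We also fix the data $r,M,\delta,g$ of each of these sheets.

\medskip\noindent\emph{Step 2: choice of the base point.}
Passing to a subsequence, we may assume that the compact sets
\[
\{(n/L,|f_n|^{1/L}):n\in\supp f\}\cup(\partial\Omega\times\{0\})
\]
converge in the Hausdorff metric. Let $e^{F(x)}$ be the greatest height of the limit above $x\in\partial\Omega$. Then $F$ is upper semicontinuous and $F\le0=F(x_0)$.

Let $\eps>0$ be small in terms of the data fixed in Step 1. For $|s|<\eps^2$, put
\[
q_s(x)=s\,\tau_0\cdot(x-x_0)+\eps|x-x_0|^2 .
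\]
Any maximum point $x_1$ of $F-q_s$ satisfies $q_s(x_1)\le F(x_1)\le0$. Hence $|x_1-x_0|\le\eps$ and $F(x_1)\ge-\eps^3$. The function $s\mapsto\max(F-q_s)$ is convex, and $\tau_0\cdot x$ is a coordinate on $\partial\Omega$ near $x_0$. The maximum point is therefore unique for all but countably many $s$. By \eqref{eq:domain}, one of the following holds.
\begin{enumerate}[(I)]
\item For some $s$, the maximum point $x_1$ is unique and $\nu(x_1)$ is irrational.
\item A point $x_1$ with rational normal is a maximum point for two values $s_1<s_2$.
\end{enumerate}
In case (II), for every $s\in(s_1,s_2)$ there is $c>0$ such that
\begin{equation}\label{eq:corner}
(F-q_s)(x)-(F-q_s)(x_1)\le\min_{j=1,2}(s_j-s)\,\tau_0\cdot(x-x_1)\le-c\,|\tau_0\cdot(x-x_1)| ,
\end{equation}
so $x_1$ is again the unique maximum point. We write $\nu=\nu(x_1)$ and $\mu=\nabla q_s(x_1)$.

In case (II) we choose $s\in(s_1,s_2)$ so that $\gamma(\mu,\nu)$ is compact. To see that this is possible, take a basis $m_1,m_2$ of $\Z^2$ with $m_1\perp\nu$. Regard $P$ as a Laurent polynomial in $e^{m_2\cdot\zeta}$. Its two extreme coefficients and its discriminant are non-zero Laurent polynomials in $e^{m_1\cdot\zeta}$. It suffices that they have no zero of modulus $e^{m_1\cdot\mu}$, and this excludes only finitely many $s$.

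In both cases, let $n_L$ maximise $|f_n|e^{-Lq_s(n/L)}$, and let $\mu_L=\nabla q_s(n_L/L)$. Then $n_L/L\to x_1$, $\mu_L\to\mu=O(\eps^2)$, $\nu_L\to\nu$ and $L^{-1}\log|f_{n_L}|\to F(x_1)$. By maximality,
\begin{equation}\label{eq:max}
|f_n|\le|f_{n_L}|\,e^{\mu_L\cdot(n-n_L)+\eps|n-n_L|^2/L}.
\end{equation}
Along a further subsequence, the limit
\[
\mathsf f_n=\lim_{L\to\infty}e^{-\mu_L\cdot n}f_{n_L+n}/f_{n_L}
\]
exists for every $n$, and $L\Omega-n_L$ converges locally to a half-plane $\{\nu\cdot x>\rho_0\}$. We have $|\mathsf f_n|\le1=\mathsf f_0$. If $f_n\ne0$, then $n\notin L\Omega$ and $n+m\in L\Omega$ for some $m\in S$. Thus $\mathsf f$ is supported in the strip $\{\rho_0-h(\nu)\le\nu\cdot n\le\rho_0\}$.

\medskip\noindent\emph{Step 3: absent waves annihilate $\mathsf f$.}
Consider one of the sheets fixed in Step 1. Let $t_L$ and $t$ be its perturbations for the data $(P_L,\mu_L,\nu_L)$ and $(P,\mu,\nu)$, respectively. They are $M$-sheets, and $t_L\to t$. Put
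\[
\tilde g_n=\frac{g_n\,e^{-\mu_L\cdot(n-n_L)}}{f_{n_L}},\qquad
H_L(\eta)=\sum_n\tilde g_n\,e^{-i\eta y-t_L(\eta)\rho}.
\]
By (b), $|H_L|\le e^{(C\eps-c)L}$ on $I$ for large $L$, with $c$ and $C$ independent of $\eps$. So $H_L$ is negligible on $I$. Moreover,
\begin{equation}\label{eq:growth}
|\tilde g_n|\le Ce^{2\eps y^2/L}.
\end{equation}
On $LB(x_0,\delta)$ this follows from \eqref{eq:parabola} and \eqref{eq:max}. On the rest of the support it holds because $|\tilde g_n|\le e^{C\eps^2L}$ and $|y|\ge\delta L/2$.

Let $\lambda=8AMr$, and let $G_L$ be the Gaussian \eqref{eq:gaussian}. We may assume that $16\eps\le\lambda$. For $\chi$ as in \eqref{eq:annihilate},
\[
\sum_n\tilde g_n\int_I(\chi*G_L)(\eta)\,e^{-i\eta y-t_L(\eta)\rho}\dd\eta=\int_I(\chi*G_L)\,H_L\dd\eta\longrightarrow0 .
\]
By \eqref{eq:growth} and Lemma~\ref{lem:packet}, the terms on the left are $O((1+|y|)^{-2}e^{-\lambda y^2/8L})$. Those outside $LB(x_0,\delta)$ are therefore negligible. The others occupy $O(1)$ sites per unit length, so we may pass to the limit term by term. This gives \eqref{eq:annihilate}.

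For small $\eps$, the perturbed compact arcs are still embedded and disjoint, and their total length exceeds $2\pi h(\nu)$. In case (I), Lemma~\ref{lem:strip}(i) contradicts $\mathsf f_0=1$.

\medskip\noindent\emph{Step 4: rational normals.}
In case (II), let $\mathcal D$ be the union of the components of $\gamma(\mu,\nu)$ which meet the perturbed arcs. By Lemma~\ref{lem:strip}(ii), it remains to show that $\mathcal D$ is covered by arcs which annihilate $\mathsf f$.

By \eqref{eq:corner} and the definition of $F$, there is $c>0$ such that, for all small $\delta'$,
\[
|f_n|\le|f_{n_L}|\,e^{\mu_L\cdot(n-n_L)-c|n-n_L|+o(L)}\qquad\text{uniformly for }|n-n_L|\le\delta'L .
\]
Define
\[
\mathcal H_L(\zeta)=\frac1{f_{n_L}}\sum_{|n-n_L|\le\delta'L}f_n\,e^{-\zeta\cdot(n-n_L)} .
\]
Since $\Re t$ is bounded on $\mathcal D$, it follows from \eqref{eq:parabola} that, for small $\delta'$ and $\zeta$ in a neighbourhood of $\mathcal D$, each term is at most $e^{-c|n-n_L|/2+o(L)}$. On this neighbourhood, $|\mathcal H_L|\le e^{o(L)}$, and decreasing $\delta'$ changes $\mathcal H_L$ negligibly.

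For any sheet of $\gamma(\mu,\nu)$ with arc in $\mathcal D$, let $H_L^1(\eta)=\mathcal H_L(\mu_L+i\eta\tau_L+t_L(\eta)\nu_L)$. This function is holomorphic and at most $e^{o(L)}$ on a fixed complex neighbourhood of $I$. For the sheets of Step 3, the integral
\[
\int_IG_L(\eta-\eta')\,H^1_L(\eta)\dd\eta,\qquad\eta'\in[\eta_0-r,\eta_0+r],
\]
is negligible. Indeed, this is true with $H_L$ in place of $H^1_L$, and the sites with $|n-n_L|>\delta'L$ contribute negligibly by \eqref{eq:growth} and Lemma~\ref{lem:packet}. By Lemma~\ref{lem:deconv}, $H_L^1$ is negligible near $\eta_0$. Applying Lemma~\ref{lem:tc} along finite chains of overlapping sheets, we find that $\mathcal H_L$ is negligible on the zeros of $P_L$ near all of $\mathcal D$.

Now take any sheet with arc in $\mathcal D$. It is an $M$-sheet for some $M$ so large that $8AMr\ge16\eps$. Choose $\delta'\le\delta_0/M$, and let $g$ be the restriction of $f$ to $|n-n_L|\le\delta'L$. Then \eqref{eq:growth} holds by \eqref{eq:max}, and $H_L=H_L^1$ is negligible on $I$. The limiting argument of Step 3 gives \eqref{eq:annihilate}, as required.
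\end{proof}

\subsection{Condensation of the eigenmodes}
We apply Proposition~\ref{prop:peak} first with $\mu_0=0$. The energy need not be regular here.

\begin{theorem}\label{thm:skin}
Let $T_L\psi^L=E_L\psi^L$, with $\|\psi^L\|=1$ and $E_L\to E$. Assume that $a-E$ has no repeated factor and that $0$ is not a minimum point of $R_E$. Let
\[
\Gamma=\{x\in\partial\Omega:\partial^+_{\nu(x)}R_E(0)\ge0\}.
\]
\begin{enumerate}[(i)]
\item The convex hull of $\Gamma$ does not contain $\Omega$, and $\|\psi^L\|_{LK}$ is negligible for every compact set $K$ disjoint from this hull.
\item If all Fermi points of $(E,0)$ are transversal, then $\|\psi^L\|_{LK}$ is negligible for every compact set $K$ disjoint from $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
The vectors $u=\psi^L$ form a quasimode. The set $\Gamma$ is compact and contains every peak, so $P_Lu=f$ is negligible on $LK$ whenever $K$ is compact and disjoint from $\Gamma$.

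(i) There is a unit vector $\nu$ with $\partial_\nu^+R_E(0)<0$. The points of $\overline\Omega$ which minimise $\nu\cdot x$ have inward normal $\nu$. They lie outside $\Gamma$, and hence outside its hull. Next, let $x$ be any point outside the hull, and choose an affine function $\ell$ with $\ell(x)>0$ and $\ell<0$ on $\Gamma$. For small $\sigma>0$, the sequence $e^{\sigma L\ell(n/L)}f_n$ is negligible. By Lemma~\ref{lem:division} for the symbol $P_L(\cdot-\sigma\nabla\ell)$, so is $e^{\sigma L\ell(n/L)}u_n$. Thus $u_n$ is negligible for $n/L$ near $x$.

(ii) Since $\Omega$ is connected and $\Gamma\ne\partial\Omega$, every component of $\R^2\setminus\Gamma$ contains a disc outside $\overline\Omega$, where $u$ vanishes. Lemma~\ref{lem:interior} applies to each component and each $k$. By compactness, $U(x,i\theta)$ is negligible on $K\times\T^2$. The claim follows from
\[
u_n=\frac1{4\pi^2}\int_{\T^2}U(n/L,i\theta)\,e^{i\theta\cdot n}\dd\theta .\qedhere
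\]
\end{proof}

\section{Generalised Brillouin zone}\label{sec:gbz}

\subsection{Decay rate of the eigenmodes}
In the gauge $\mu(E)$, the derivative in Proposition~\ref{prop:peak} vanishes in every direction. This leads to our main result.

\begin{theorem}\label{thm:gbz}
Let $E$ be a regular energy, and let $\mu=\mu(E)$.
\begin{enumerate}[(i)]
\item For every disc $B\subset\Omega$ and every $\eps>0$, there is $L_0$ such that
\[
\|e^{-\mu\cdot n}\psi\|\le e^{\eps L}\Big(\|e^{-\mu\cdot n}(T_L-E')\psi\|+\|e^{-\mu\cdot n}\psi\|_{LB}\Big)
\]
for all $L\ge L_0$, all $E'$ with $|E'-E|\le1/L_0$, and all vectors $\psi$ on $\Lambda_L$.
\item If $T_L\psi^L=E_L\psi^L$, with $\|\psi^L\|=1$ and $E_L\to E$, then for every non-empty open set $O\subset\Omega$,
\[
\lim_{L\to\infty}\frac1L\log\|\psi^L\|_{LO}=\sup_{x\in O}\mu\cdot x-\sup_{x\in\Omega}\mu\cdot x .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
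Take $\mu_0=\mu$. If (i) fails, there are counterexamples $\psi$ with $L\to\infty$ and $E'=E_L\to E$. Normalise them so that $u_n=e^{-\mu\cdot n}\psi_n$ has norm one. On $\Lambda_L$ we have $P_Lu=e^{-\mu\cdot n}(T_L-E_L)\psi$. Thus $u$ is a quasimode which is negligible on $LB$. By Lemma~\ref{lem:division}, it has a peak $x_0$. Proposition~\ref{prop:peak} gives $\partial^+_{\nu(x_0)}R_E(\mu)>0$, which contradicts $\nabla R_E(\mu)=0$.

For (ii), write $\psi^L_n=c_Le^{\mu\cdot n}u_n$ with $c_L>0$ and $\|u\|=1$. By (i), $e^{-o(L)}\le\|u\|_{LB}\le1$ for every disc $B\subset\Omega$. Hence
\[
L^{-1}\log\|\psi^L\|_{LO}=L^{-1}\log c_L+\sup_{x\in O}\mu\cdot x+o(1).
\]
The choice $O=\Omega$ determines the first term on the right.
\end{proof}

By Lemma~\ref{lem:interior}(i), the Gaussian transform of $u$ is negligible inside $\Omega$ at every real wave vector other than a Fermi point of $(E,\mu(E))$. At regular energies, the eigenmodes are therefore carried by the complex wave vectors in
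\[
\mathcal Y^*=\{\mu(E)+ik:\ E\text{ regular},\ k\in\T^2,\ a(\mu(E)+ik)=E\}.
\]
This is the regular part of the generalised Brillouin zone of \cite{WSW}, and it does not depend on $\Omega$.

Let $\mathcal N$ consist of the critical values of $k\mapsto a(ik)$ on $\T^2$ and the finitely many $E$ for which $a-E$ has a repeated factor. This is a semi-algebraic null set, so it lies on finitely many real algebraic curves. For $E\notin\mathcal N$, the vector of mean winding numbers $\mathbf w(E)=\nabla R_E(0)$ is well defined.

\begin{corollary}[Topological criterion]\label{cor:criterion}
Let $T_L\psi^L=E_L\psi^L$, with $\|\psi^L\|=1$ and $E_L\to E\in a(i\T^2)\setminus\mathcal N$.
\begin{enumerate}[(i)]
\item If $\mathbf w(E)\ne0$, then $\|\psi^L\|_{LK}$ is negligible for every compact set $K$ disjoint from $\{x\in\partial\Omega:\mathbf w(E)\cdot\nu(x)\ge0\}$.
\item If $\mathbf w(E)=0$, then $\|\psi^L\|_{LB}\ge e^{-o(L)}$ for every disc $B\subset\Omega$.
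\end{enumerate}
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{thm:skin}(ii). In the second case, $E$ is regular with $\mu(E)=0$, and Theorem~\ref{thm:gbz} applies.
\end{proof}

For a reciprocal lattice, $a_m=a_{-m}$, the function $R_E$ is even and case (ii) always occurs. At these energies, any skin effect is weaker than exponential. This is consistent with the algebraic localisation reported in \cite{ZSS}.

\subsection{Regular energies}
The limiting spectrum proposed in \cite{WSW} is the set $\Sigma(a)$ of energies $E$ such that $(E,\mu)$ has a Fermi point for every minimum point $\mu$ of $R_E$.

\begin{proposition}\label{prop:generic}
Assume that $S$ contains $\pm e_1$ and $\pm e_2$. For Lebesgue-almost every $(a_m)\in\C^S$, all energies in $\Sigma(a)$ outside a real algebraic curve are regular.
\end{proposition}

\begin{proof}
At a non-singular, non-transversal zero $\zeta_j$ of a symbol $P$, we can write $\nabla P(\zeta_j)=c_jv_j$, with $c_j\ne0$ and $v_j$ a real unit vector. Let $\mathcal E\subset\C^S$ be the set of symbols which have either a singular zero, or two or three distinct such zeros $\zeta_j$ with a common real part and linearly dependent $v_j$. This set is semi-algebraic, and we claim that it has empty interior.

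Symbols with a singular zero form a null set, as one sees by varying the constant term. If the claim failed, semi-algebraic selection \cite{BCR} would give such zeros $\zeta_j$ depending smoothly on $P$ in an open set. Differentiating $P(\zeta_j)=0$ in a direction $Q\in\C^S$ gives $Q(\zeta_j)+c_jv_j\cdot\dot\zeta_j=0$. The vectors $\Re\dot\zeta_j$ coincide. A non-trivial real relation $\sum_j\alpha_jv_j=0$ therefore yields
\[
\Re\sum_j\alpha_jQ(\zeta_j)/c_j=0\qquad\text{for all }Q\in\C^S .
\]
However, $\theta\mapsto(\cos\theta_1,\sin\theta_1,\cos\theta_2,\sin\theta_2)$ embeds $\T^2$ in a sphere, where any three distinct points are affinely independent. The values $Q(\zeta_j)$ can thus be prescribed freely, which is a contradiction.

Hence $\mathcal E$ lies in a real algebraic hypersurface. For almost every $a$, the energies with $a-E\in\mathcal E$ lie on a real algebraic curve. Suppose that $a-E\notin\mathcal E$ and that $E$ is not regular. We show that $E\notin\Sigma(a)$.

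Let $\mu$ minimise $R_E$, and put $P=a(\mu+\cdot)-E$. This symbol has no repeated factor and at most two non-transversal zeros on $i\T^2$. Transversal zeros are isolated, so the semi-algebraic set of Fermi points is finite and $\nabla R_P(0)=0$. Since $E$ is not regular, no Fermi point is transversal. There are thus at most two, and their vectors $v_j$ are independent.

After a change of lattice basis, the Fermi points have distinct first coordinates and $\partial_2P\ne0$ at each. Near them, the zeros of $P$ are graphs $\zeta_2=t_j(\zeta_1)$, whose slopes $t_j'$ at the Fermi points are real and distinct. The winding number of $\theta_2\mapsto P(i\theta)$ is a function of $\theta_1$ with mean zero and with at most two jumps, each of size at most one. It must vanish identically. So there are signs $\sigma_j$ with $\sigma_j\Re t_j(i\theta_1)\ge0$ near the $j$-th Fermi point. Choose $\xi\in\R^2$ with $\sigma_j(t_j'\xi_1-\xi_2)>0$ for each $j$. For small $s>0$, we then have $\sigma_j(\Re t_j(s\xi_1+i\theta_1)-s\xi_2)>0$ near that point, and $P$ has no zero on $s\xi+i\T^2$. The vector $\nabla R_P(s\xi)$ is integral and tends to $0$ with $s$, so it vanishes. Hence $\mu+s\xi$ is a minimum point without Fermi points.
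\end{proof}

We finish with an open set of symbols for which most eigenvalues are provably regular.

\begin{example}
Let $a^0(\zeta)=2\cosh\zeta_1+2i\cosh\zeta_2$ and, for small $\sigma>0$, let $K_\sigma=\{E:|\Re E|,|\Im E|\le2-\sigma\}$. Every $E\in K_\sigma$ is regular for $a^0$, with $\mu(E)=0$ and four Fermi points, all transversal. Let $a$ be a sufficiently small perturbation of $a^0$ with $S=\{0,\pm e_1,\pm e_2,\pm(e_1+e_2)\}$. The edges of this hexagon are primitive, so $a-E$ never has a repeated factor. By continuity and convexity, the minimum points of $R_E$ stay close to $0$. Hence every $E\in K_\sigma$ is regular for $a$.

Assume also that $|a-a^0|\le\sigma$ on $i\T^2$, and let $\varphi(x)=\max(|x|-2+2\sigma,0)/\sigma$. The real parts of the eigenvalues $\lambda_j$ of a matrix are majorised by the eigenvalues of its Hermitian part \cite[Chapter III]{Bhatia}. Together with Jensen's inequality, this gives
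\[
\frac1{|\Lambda_L|}\sum_j\varphi(\Re\lambda_j)\le\frac1{4\pi^2}\int_{\T^2}\varphi(\Re a(i\theta))\dd\theta=O(\sqrt\sigma).
\]
The same bound holds for the imaginary parts. For every $L$, all but a fraction $O(\sqrt\sigma)$ of the eigenvalues of $T_L$ therefore lie in $K_\sigma$.
\end{example}

\section{Concluding remarks}\label{sec:end}

We have shown that the two main statements of the one-dimensional theory of skin modes survive in curved planar domains. Winding numbers, now averaged, decide whether and where a mode condenses. A single complex Brillouin zone, computed from the symbol, gives the exact decay rate of every mode at a regular energy.

Our results concern eigenmodes. We do not prove the formula of \cite{WSW} for the limiting density of eigenvalues and, for a general symbol, we do not bound the proportion of eigenvalues near the exceptional curves. At energies which are not regular, only Theorem~\ref{thm:skin} is available. This is the situation for lattices which become Hermitian after an imaginary gauge transformation. We also leave the factor $e^{o(L)}$ undetermined.

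Polygons are not covered, and shape-dependent behaviour has been reported for them \cite{ZYF,XXH}. Systems with several bands need further hypotheses, since a direct sum of two lattices has two unrelated decay rates. In three or more dimensions, the branch points that we avoided by the choice of $s$ in Step 2 can no longer be avoided, and a new argument is required. Finally, applying the theory to planar arrays of resonators without truncating their capacitance matrix would require couplings of infinite range.

\appendix
\section{Exponential estimates}\label{app}

The first lemma is an immediate consequence of the two-constants theorem \cite[Section 4.3]{Ransford}.

\begin{lemma}\label{lem:tc}
Let $H_L$ be holomorphic on a connected open set $D\subset\C$ and negligible on a segment in $D$. If $|H_L|\le e^{O(L)}$, then $H_L$ is negligible on a neighbourhood of each interior point of the segment. If $|H_L|\le e^{o(L)}$, then $H_L$ is negligible on every compact subset of $D$.
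\end{lemma}

\begin{lemma}[Non-stationary phase]\label{lem:phase}
Let $\beta\in C_c^\infty(\R^2)$ equal one near $0$. On a complex neighbourhood of $\supp\beta$, let $\sigma_L$ be holomorphic and uniformly bounded, and let $\Phi_L$ be holomorphic and converge uniformly to $\Phi$. Assume that $\Re\Phi(\kappa)\le-c|\kappa|^2$ on $\supp\beta$ and that $\nabla\Phi(0)=iX_0$ with $X_0\in\R^2$. Then, for every $\eps>0$,
\[
(1+|X|)^3\int\beta\,\sigma_L\,e^{L(\Phi_L(\kappa)-iX\cdot\kappa)}\dd\kappa
\]
is negligible for real $X$ with $|X-X_0|\ge\eps$. The estimate is uniform over compact families of phases.
\end{lemma}

\begin{proof}
Take a cut-off $0\le\beta_1\le1$, equal to one near $0$ and supported in the interior of $\{\beta=1\}$. Deform the contour to $\kappa-is\beta_1(\kappa)(X-X_0)/|X-X_0|$. For small $s>0$, the real part of the limiting phase is at most
\[
-c|\kappa|^2-s\beta_1(\eps-C|\kappa|-Cs)\le-\tfrac12c|\kappa|^2-\tfrac12s\beta_1\eps ,
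\]
which is uniformly negative. So the integral is negligible. Integration by parts on the real contour also bounds it by $e^{o(L)}(1+|X|)^{-6}$. Take the geometric mean of the two bounds.
\end{proof}

In the remaining two lemmas, $I=[\eta_0-2r,\eta_0+2r]$ and, for $\lambda>0$,
\begin{equation}\label{eq:gaussian}
G_L(\eta)=\sqrt{\frac L{2\pi\lambda}}\;e^{-L\eta^2/2\lambda}.
\end{equation}

\begin{lemma}[Wave packets]\label{lem:packet}
Let $t$ be holomorphic on $|\eta-\eta_0|<4r$, with $|\Re t|\le Mr$ and $|t'|\le M$. Let $\lambda=8AMr$, $|y|\le L/(8AM)$ and $|\rho|\le A(1+y^2/L)$. Then, for $\eta'\in[\eta_0-r,\eta_0+r]$ and $\chi\in C_c^\infty((\eta_0-r,\eta_0+r))$,
\begin{align*}
\Big|\int_IG_L(\eta-\eta')\,e^{-i\eta y-t(\eta)\rho}\dd\eta\Big|&\le C\sqrt L\,e^{-\lambda y^2/4L},\\
\Big|\int_I(\chi*G_L)(\eta)\,e^{-i\eta y-t(\eta)\rho}\dd\eta\Big|&\le C(1+|y|)^{-2}e^{-\lambda y^2/4L},
\end{align*}
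where $C$ depends only on $A$, $M$, $r$ and $\chi$.
\end{lemma}

\begin{proof}
Move the contour to $\Im\eta=-\lambda y/L$, which has modulus at most $r$, and add two vertical sides. Throughout, $|e^{-t\rho}|\le Ce^{\lambda y^2/8L}$.

On the horizontal side, $|e^{-i\eta y}|=e^{-\lambda y^2/L}$ and
\[
|G_L(\eta-\eta')|\le C\sqrt L\,e^{\lambda y^2/2L},\qquad|(\chi*G_L)^{(j)}(\eta)|\le C_j\,e^{\lambda y^2/2L}.
\]
This gives the first bound on that side, and the second for bounded $y$. For large $|y|$, we have $|t'\rho|\le AM+|y|/8$. The phase therefore has derivative of modulus at least $|y|/2$, and its higher derivatives are $O(|y|)$. Two integrations by parts gain the factor $|y|^{-2}$.

On the vertical sides, $\Re\eta$ is at distance at least $r$ from $\eta'$ and from $\supp\chi$. Also $L(\Im\eta)^2/2\lambda+y\Im\eta\le0$ and $\lambda y^2/L\le Lr^2/\lambda$. The integrands there, and the boundary terms, are thus at most
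\[
C\sqrt L\,e^{-Lr^2/2\lambda+\lambda y^2/8L}\le C\sqrt L\,e^{-Lr^2/8\lambda}\,e^{-\lambda y^2/4L}.
\]
Since $|y|\le L$, this is smaller than required.
\end{proof}

\begin{lemma}[Deconvolution]\label{lem:deconv}
Let $H_L$ be holomorphic, with $|H_L|\le e^{o(L)}$, on a fixed neighbourhood of $I$. If $\int_IG_L(\eta-\eta')H_L(\eta)\dd\eta$ is negligible for real $\eta'$ near $\eta_0$, then $H_L$ is negligible near $\eta_0$.
\end{lemma}

\begin{proof}
Take $\eta_0=0$ and fix a small $r_1>0$. Let $p$ be the Taylor polynomial of $H_L$ of degree $N=\lfloor\alpha L\rfloor$, where $\alpha>0$ is small. By Cauchy's estimates, $|H_L-p|\le e^{o(L)}(2/3)^N$ for $|\eta|\le2r_1$, and $|p(\eta)|\le e^{o(L)}\max(1,|\eta|/3r_1)^N$ everywhere.

For $|\eta'|\le r_1$, the region $|\eta|\ge2r_1$ contributes $O(e^{-cL})$ to the Gaussian integrals of both $H_L$ and $p$, with $c$ independent of small $\alpha$. As $\log(3/2)>1/3$, the polynomial $q=G_L*p$ satisfies $|q|\le e^{-\alpha L/3}$ on $[-r_1,r_1]$ for large $L$. By Bernstein's lemma on the growth of polynomials \cite[Section 5.5]{Ransford}, $|q|\le e^{-\alpha L/4}$ on a disc $|\eta|\le r_2$, where $r_2\le r_1$ does not depend on $\alpha$.

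On this disc, differentiation has norm at most $N/r_2$ on polynomials of degree at most $N$. Since $p=\exp(-\frac\lambda{2L}\partial_\eta^2)\,q$, we obtain there
\[
|p|\le\exp\big(\lambda\alpha^2L/2r_2^2-\alpha L/4\big),
\]
which is negligible when $\alpha$ is small.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABCDH} H. Ammari, S. Barandun, J. Cao, B. Davies and E. O. Hiltunen, \emph{Mathematical foundations of the non-Hermitian skin effect}, Arch. Ration. Mech. Anal. 248 (2024); arXiv:2306.15587.
\bibitem{3D} H. Ammari, S. Barandun, J. Cao, B. Davies, E. O. Hiltunen and P. Liu, \emph{The non-Hermitian skin effect with three-dimensional long-range coupling}, arXiv:2311.10521.
\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{dBH1} Y. de Bruijn and E. O. Hiltunen, \emph{Mathematical foundation for the generalised Brillouin zone of $m$-banded Toeplitz operators}, arXiv:2602.09734.
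\bibitem{dBH2} Y. de Bruijn and E. O. Hiltunen, \emph{Non-Bloch band theory for finite banded non-Hermitian Toeplitz matrices}, arXiv:2610.13715.
\bibitem{Coburn} L. A. Coburn, \emph{Weyl's theorem for nonnormal operators}, Michigan Math. J. 13 (1966), 285--288.
\bibitem{JT} B. Jessen and H. Tornehave, \emph{Mean motions and zeros of almost periodic functions}, Acta Math. 77 (1945), 137--279.
\bibitem{KSB} L. Koekenbier and H. Schulz-Baldes, \emph{Transfer matrix analysis of non-hermitian Hamiltonians: asymptotic spectra and topological eigenvalues}, arXiv:2403.18942.
\bibitem{PR} M. Passare and H. Rullg\aa rd, \emph{Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004), 481--507.
\bibitem{RRS} V. Rabinovich, S. Roch and B. Silbermann, \emph{Limit Operators and Their Applications in Operator Theory}, Birkh\"auser, 2004.
\bibitem{Ransford} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.
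\bibitem{SS} P. Schmidt and F. Spitzer, \emph{The Toeplitz matrices of an arbitrary Laurent polynomial}, Math. Scand. 8 (1960), 15--38.
\bibitem{Sj} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).
\bibitem{WSW} H.-Y. Wang, F. Song and Z. Wang, \emph{Amoeba formulation of non-Bloch band theory in arbitrary dimensions}, Phys. Rev. X 14 (2024), 021011.
\bibitem{XXH} Y. Xiong, Z.-Y. Xing and H. Hu, \emph{Non-Hermitian skin effect in arbitrary dimensions: non-Bloch band theory and classification}, arXiv:2407.01296.
\bibitem{YW} S. Yao and Z. Wang, \emph{Edge states and topological invariants of non-Hermitian systems}, Phys. Rev. Lett. 121 (2018), 086803.
\bibitem{YM} K. Yokomizo and S. Murakami, \emph{Non-Bloch band theory of non-Hermitian systems}, Phys. Rev. Lett. 123 (2019), 066404.
\bibitem{ZSS} K. Zhang, C. Shu and K. Sun, \emph{Algebraic non-Hermitian skin effect and generalized Fermi surface formula in arbitrary dimensions}, arXiv:2406.06682.
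\bibitem{ZYF} K. Zhang, Z. Yang and C. Fang, \emph{Universal non-Hermitian skin effect in two and higher dimensions}, Nat. Commun. 13 (2022), 2496.
\end{thebibliography}

\end{document}
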